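\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{ddd}[theorem]{Definition}
\newtheorem{kor}[theorem]{Corollary}
\newtheorem{con}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{ex}[theorem]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\DM}{\mathbf{DM}}
\newcommand{\Gr}{\mathbf{Gr}}
\newcommand{\Cell}{\mathbf{Cell}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Spec}{Spec}
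\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Motivic cohomological dimension and Beilinson's conjecture for arithmetic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the function field of a curve over a global field has finite rational motivic cohomological dimension. If the generic fibre of a regular arithmetic surface $X$ has gonality $r\ge2$, then the Adams weights of $K_m(X)\otimes\Q$ are at most $(m+r+1)/2$ for every $m\ge2$. This proves Beilinson's conjecture on the regulator in all larger weights. For elliptic and hyperelliptic curves our bound is the predicted one. These results follow from an inequality which holds for finite extensions of arbitrary fields.
\end{abstract}

\tableofcontents

\section{Introduction}

Beilinson's conjecture predicts that the weights occurring in the group $K_m$ of a fixed arithmetic scheme stay within a bounded distance of $m/2$. The known general upper bound is about twice as large. We prove an upper bound of the predicted form for all arithmetic surfaces. Our tool is a lift of the motivic Chern classes of a field to a differential graded algebra whose cohomological dimension can be controlled.

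Subsection \ref{ss:conj} recalls the conjecture, and Subsection \ref{ss:res} states the results and their limits. In Subsection \ref{ss:idea} we describe the idea of the proof and the earlier work on which it draws. Subsection \ref{ss:org} is a guide to the remaining sections.

\subsection{Beilinson's conjecture and the weights of $K$-theory}\label{ss:conj}

For a regular scheme $X$ let $K_m(X)^{(n)}\subseteq K_m(X)\otimes\Q$ be the subspace on which the Adams operations $\psi^k$ act by $k^n$. The rational motivic cohomology of $X$ is
$$H^i(X,\Q(n)):=K_{2n-i}(X)^{(n)}\ .$$

\begin{con}[Beilinson \cite{Bei84}]\label{conj}
Let $X$ be regular, proper and flat over $\Z$. For $m\ge2$ and all $n$, the regulator is an isomorphism
$$K_m(X)^{(n)}\otimes\R\longrightarrow H^{2n-m}_{Hodge}(X,\R(n))\ .$$
\end{con}

This conjecture underlies the choice of absolute Hodge cohomology in the differential algebraic $K$-theory of Bunke and Tamme, and part of their calculation of that theory is conditional on it \cite[Subsections 3.4 and 5.2]{BT15}. For number rings it holds by Borel's theorem \cite{Bor74}.

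The next case is that of arithmetic surfaces, i.e.\ $\dim X=2$. Here the target of the regulator vanishes unless $i=2n-m$ is $1$, $2$ or $3$. The conjecture thus contains two vanishing statements. The one for $i\le0$ is the Beilinson--Soul\'e conjecture. The other one is
\begin{equation}\label{eq:pred}
K_m(X)^{(n)}=0\qquad\text{if } m\ge2 \text{ and } 2n-m\ge4\ .
\end{equation}
Soul\'e \cite{Sou85} proved the vanishing for $n>m+\dim X$. For $n=m$ the question concerns the Milnor $K$-theory of the function field, which is torsion in large degrees by the work of Bass and Tate \cite{BaT73}. To our knowledge, no vanishing range $2n-m\ge\mathrm{const}$ was known for any curve of positive genus over a number field.

\subsection{The results}\label{ss:res}

\begin{theorem}\label{thm:A}
Let $X$ be a connected regular scheme of dimension two which is flat and of finite type over $\Z$. Let $r\ge2$, and assume that a component of $X\otimes\overline\Q$ admits a dominant map of degree at most $r$ to $\bP^1$. Then
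$$K_m(X)^{(n)}=0\qquad\text{if } m\ge2\text{ and }2n-m\ge r+2\ .$$
In particular, if $X$ is proper, then Conjecture \ref{conj} holds for all these pairs $(m,n)$.
\end{theorem}

For a curve of genus $g\ge1$ one can always take $r=\lfloor (g+3)/2\rfloor$. So \eqref{eq:pred} holds for every arithmetic surface with the possible exception of a number of weights which is bounded independently of $m$. For $r=2$ there is no exception.

\begin{kor}\label{kor:hyp}
The prediction \eqref{eq:pred} holds for regular models of all elliptic and all hyperelliptic curves over number fields.
\end{kor}

We deduce Theorem \ref{thm:A} from a statement without arithmetic hypotheses. We define the \emph{motivic cohomological dimension} of a field $L$ by
$$\cd(L):=\sup\{i\mid H^i(L,\Q(n))\neq0\text{ for some }n\}\ .$$

\begin{theorem}\label{thm:B}
For every finite field extension $L/K$ we have
$$\cd(L)\le\cd(K)+[L:K]-1\ .$$
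In particular, if $k$ is a global field and $[L:k(x)]=r$, then $\cd(L)\le r+1$.
\end{theorem}

Parshin's conjecture predicts that the higher $K$-groups of a smooth projective variety over a finite field are torsion. Theorem \ref{thm:B} proves the corresponding range of weights for all surfaces.

\begin{kor}\label{kor:P}
Let $X$ be a connected smooth surface over a finite field which admits a dominant rational map of degree $r$ to $\bP^2$. Then $K_m(X)^{(n)}=0$ if $n\ge3$ and $2n-m\ge r+2$.
\end{kor}

We do not prove Conjecture \ref{conj} in the degrees $2n-m\le r+1$. These include the Beilinson--Soul\'e range and all degrees in which the regulator can be non-zero. Since our bound depends on $r$, it also does not allow an induction over the dimension of $X$.

\subsection{The idea of the proof}\label{ss:idea}

For Milnor $K$-theory, i.e.\ for $i=n$, Theorem \ref{thm:B} is classical. Bass and Tate \cite{BaT73} showed that for a simple extension of degree $r$ the $K^M_*(K)$-module $K^M_*(L)$ is generated in degrees less than $r$, and Becher \cite{Bec02} lowered this bound to $\log_2 r$. These arguments manipulate symbols, and no description by symbols is known for general $i$ and $n$.

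Our argument is suggested by the conjectural theory of mixed Tate motives. There, the motivic cohomology of $L$ is the cohomology of a graded Lie algebra $\mathfrak g_L$, and by a conjecture of Goncharov \cite{Gon01} the dual of $\mathfrak g_L$ is spanned by multiple polylogarithms. These are attached to finite sets of points of the affine line, and their definition involves only differences of points. Let us forget the multiplication of $L$ and view its elements as affine linear functions on $\bA^{r-1}_K$. If $Y$ is the complement of all $K$-rational hyperplanes, then $Y$ has a tautological $L$-point, and every finite subset of $\bA^1(L)$ lifts to a set of disjoint sections of $\bA^1_Y$. So $\mathfrak g_L$ should be a \emph{sub}algebra of $\mathfrak g_Y$. The cohomological dimension of $Y$ is at most $\cd(K)+r-1$, and passing to a subalgebra does not increase the cohomological dimension.

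The proof uses none of these conjectures. We let $\cA(-)$ denote the differential graded algebra of motivic cochains and choose a factorization $\cA(Y)\to D\to\cA(L)$ in which $D$ arises by adjoining free commuting variables of degrees $\le0$. This is the analogue of passing to a subalgebra. For a suitable choice of $D$, a diagram of mixed Tate motives lifts to $D$-modules as soon as its objects do. We lift the motives of hyperplane arrangements by moving one hyperplane at a time. From these we assemble projective spaces together with the action of the discrete group $GL_N(L)$. This lifts the Chern classes to $D$, and Chern classes exhaust the motivic cohomology of positive weight.

Several ingredients go back to earlier work. The programme of constructing Chern classes from pairs of hyperplane arrangements is due to Beilinson, MacPherson, Schechtman, Goncharov and Varchenko \cite{BMS87,BGSV90,Gon00}. Our cell structure is a linear version of the skeleta of Beilinson and Nori \cite{Nor02}. The description of Tate motives by graded modules is due to Bloch--Kriz, Kriz--May and Spitzweck \cite{BK94,KM95,Spi10}, and the punctured line is studied in this language in \cite{EL07}. The closest recent work is that of Kupers, Rudenko and Sierra \cite{KRS1,KRS2}. They construct, for every field, a Lie coalgebra spanned by multiple polylogarithms, and they conjecture that it computes motivic cohomology. They prove this for number fields. We do not use their results.

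\subsection{Organization of the paper}\label{ss:org}

Section \ref{s:alg} is purely algebraic. It provides the factorization and the lifting principle. In Section \ref{s:mot} we introduce $Y$ and $D$ and show that liftability is constant along punctured lines. Section \ref{s:arr} constructs the cell structure on projective spaces and lifts the cells. In Section \ref{s:chern} we lift the Chern classes and prove the statements of Subsection \ref{ss:res}.

\section{Graded algebras and their modules}\label{s:alg}

\subsection{The weight filtration}\label{ss:wt}

Complexes are complexes of $\Q$-vector spaces and are indexed cohomologically. We say that a complex \emph{lies in degrees $\ge k$} if its cohomology vanishes in degrees $<k$. This condition is stable under extensions. In a $\Q$-linear stable $\infty$-category we write $\Map$ for the mapping complex. The homotopy groups of the mapping space are the groups $H^{i}(\Map)$ with $i\le0$.

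Let $\Gr$ be the symmetric monoidal $\infty$-category of families $(M_n)_{n\in\Z}$ of complexes, with quasi-isomorphisms inverted. We call $n$ the weight.

\begin{ddd}
An \emph{algebra} is a commutative algebra $A$ in $\Gr$ with $A_0\simeq\Q$ and $A_n\simeq0$ for $n<0$. We put
$$\cd(A):=\sup\{i\mid H^i(A_n)\ne0\text{ for some }n\}\ .$$
\end{ddd}

Let $A(n)$ be the $A$-module with $A(n)_k=A_{n+k}$, and let $\cT(A)$ be the stable subcategory of the $\infty$-category of $A$-modules generated by the $A(n)$ for $n\in\Z$. We have
$$\Map(A(m),A(n))\simeq A_{n-m}\ .$$
This complex vanishes for $m>n$ and equals $\Q$ for $m=n$. Consequently, every $M\in\cT(A)$ fits into functorial fibre sequences
\begin{equation}\label{eq:wt}
M_{>n}\to M\to M_{\le n}\ ,
\end{equation}
whose outer terms are built from shifts of the $A(m)$ with $m>n$ and $m\le n$, respectively. The graded pieces of this filtration have the form $w_n(M)\otimes A(n)$ for exact functors $w_n$ from $\cT(A)$ to perfect complexes, and $M\simeq0$ if all $w_n(M)$ vanish.

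We let $\cH(A)\subseteq\cT(A)$ be the full subcategory of those $M$ for which all $w_n(M)$ are concentrated in degree zero. Equivalently, $M$ is an iterated extension of modules $A(n)$. We do not assume that $\cH(A)$ is the heart of a $t$-structure.

A morphism of algebras $f\colon A\to B$ gives a functor $f_!:=B\otimes_A-$ from $\cT(A)$ to $\cT(B)$. It preserves \eqref{eq:wt}, and $w_n\circ f_!\simeq w_n$. In particular $f_!$ is conservative and maps $\cH(A)$ to $\cH(B)$.

\subsection{Tight morphisms}

\begin{ddd}
A morphism of algebras $f\colon A\to B$ is \emph{tight} if all components of $Q_f:=\cofib(f)\in\Gr$ lie in degrees $\ge1$.
\end{ddd}

\begin{lem}\label{lem:fac}
Every morphism of algebras $C\to B$ has a factorization $C\to D\xrightarrow{f}B$ such that $f$ is tight and $\cd(D)\le\cd(C)$.
\end{lem}

\begin{proof}
We construct algebras $C=D^0\to D^1\to\cdots$ over $B$ such that the cofibre of $D^n\to B$ lies in degrees $\ge1$ in all weights $\le n$. Given $D^{n-1}$, put $Q:=\cofib(D^{n-1}_n\to B_n)$. Let $T$ be the complex $\bigoplus_{i\le0}H^i(Q)[-i]$, placed in weight $n$, and choose a map $T\to Q$ inducing the identity on $H^i$ for $i\le0$. The composition $T[-1]\to Q[-1]\to D^{n-1}_n$ comes with a null homotopy in $B_n$. Attaching cells along it gives an algebra
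$$D^n=(D^{n-1}\otimes\Sym(T),d)$$
over $B$. It agrees with $D^{n-1}$ in weights $<n$. The cofibre of $D^n_n\to B_n$ is $\cofib(T\to Q)$, which lies in degrees $\ge1$.

The algebra $D^n$ has a filtration, finite in each weight, with graded pieces $D^{n-1}\otimes\Sym^k(T)$. Since $\Sym^k(T)$ is concentrated in degrees $\le0$, we get $\cd(D^n)\le\cd(D^{n-1})$. We set $D:=\colim_nD^n$.
\end{proof}

For $f\colon A\to B$ and $M,M'\in\cT(A)$ we define
$$Q_f(M,M'):=\cofib\big(\Map(M,M')\to\Map(f_!M,f_!M')\big)\ .$$
This is exact in both variables, and $Q_f(A(m),A(n))\simeq(Q_f)_{n-m}$. We therefore have:

\begin{lem}\label{lem:ff}
If $f$ is tight and $M,M'\in\cH(A)$, then $Q_f(M,M')$ lies in degrees $\ge1$. In particular, $f_!\colon\cH(A)\to\cH(B)$ is fully faithful, i.e.\ an equivalence on mapping spaces.
\end{lem}

\subsection{Cellular modules}

The functor $f_!$ need not be fully faithful on $\cT(A)$. It becomes so if we equip modules with skeleta.

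\begin{ddd}
A \emph{cellular $A$-module} is an eventually constant sequence $0=F_{-1}\to F_0\to F_1\to\cdots$ in $\cT(A)$ such that the \emph{cells} $(F_p/F_{p-1})[-p]$ belong to $\cH(A)$. Its \emph{total module} is $F_p$ for $p\gg0$. We let $\Cell(A)\subseteq\Fun(\mathbb N,\cT(A))$ be the full subcategory of cellular modules.
\end{ddd}

\begin{prop}\label{prop:cell}
If $f\colon A\to B$ is tight, then $f_!\colon\Cell(A)\to\Cell(B)$ is fully faithful. Its essential image consists of the cellular modules whose cells belong to the essential image of $\cH(A)$.
\end{prop}

\begin{proof}
Let $F,F'\in\Cell(A)$ have cells $H_p$ and $H'_p$. Let $\iota_p$ be the left adjoint of evaluation at $p$. It sends a module to the sequence which is zero before the $p$-th place and constant from there on. The sequence $F$ is an iterated extension of the sequences $\iota_p(H_p[p])$, and
$$\Map(\iota_p(H_p[p]),F')\simeq\Map(H_p[p],F'_p)\ .$$
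Hence the cofibre of $\Map(F,F')\to\Map(f_!F,f_!F')$ is an iterated extension of the complexes $Q_f(H_p,H'_q)[q-p]$ with $q\le p$. It lies in degrees $\ge1$ by Lemma \ref{lem:ff}. This proves the first assertion.

Now let $F\in\Cell(B)$ have cells $f_!H_p$, and assume that we have found a cellular lift $\tilde F_0\to\dots\to\tilde F_{p-1}$ of its initial segment. The module $F_p$ is the cofibre of a map $f_!H_p[p-1]\to f_!\tilde F_{p-1}$. By Lemma \ref{lem:ff} the complex $Q_f(H_p[p-1],\tilde F_{p-1})$ lies in degrees $\ge1$. So this map lifts, and we let $\tilde F_p$ be the cofibre of a lift.
\end{proof}

\section{Tate motives}\label{s:mot}

\subsection{The motivic algebra}

Our base schemes $S$ are spectra of regular domains which are localizations of algebras of finite type over a field. We let $\DM(S)$ be the symmetric monoidal stable $\infty$-category of motives with rational coefficients \cite[Section 14]{CD19}. A smooth $S$-scheme $U$ has a motive $M(U)$, whose formation commutes with base change, and
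$$H^i(\Map(M(U),\Q(n)))\cong H^i(U,\Q(n))\ .$$
The functor $M$ satisfies homotopy invariance, Zariski descent and the projective bundle formula. For a smooth divisor $U'\subset U$ with a given equation we have the Gysin sequence
\begin{equation}\label{eq:gysin}
M(U')(1)[1]\to M(U\setminus U')\to M(U)\ .
\end{equation}
It is obtained by deformation to the normal cone \cite{MV99}, and is therefore functorial for morphisms which are transversal to the divisor and preserve its equation.

By Iwanari's theorem \cite[Section 3]{Iwa18}, an invertible object with vanishing exterior square in a $\Q$-linear presentably symmetric monoidal stable $\infty$-category determines a colimit preserving symmetric monoidal functor from $\Gr$. We apply this to $\Q(-1)$ over the prime field and pull back to $S$. The right adjoint of the resulting functor $\Gr\to\DM(S)$ sends the unit to a commutative algebra $\cA(S)$ with
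$$\cA(S)_n\simeq\Map(\Q,\Q(n))\ .$$
It is an algebra in the sense of Subsection \ref{ss:wt}, and it is contravariant in $S$. The induced functor $\cT(\cA(S))\to\DM(S)$ sends $\cA(S)(n)$ to $\Q(n)$. It is fully faithful since it induces equivalences on the mapping complexes between generators, and it turns extension of scalars into pull-back; compare \cite{Spi10}. We use it to identify $\cH(S):=\cH(\cA(S))$ with the category of iterated extensions of the motives $\Q(n)$.

\subsection{The linearization of a finite extension}\label{ss:lin}

Until the end of Subsection \ref{ss:lift} we fix an infinite field $K$ and an extension $L/K$ of degree $r$. Let
$$s\colon L\to\Sym_K(L)/(s(1)-1)\cong K[y_1,\dots,y_{r-1}]$$
be the canonical $K$-linear map. It identifies $L$ with the polynomials of degree $\le1$. We let $R$ be the localization of this polynomial ring at all $s(a)$ with $a\neq0$, and $Y:=\Spec(R)$. There is a homomorphism of $K$-algebras $\epsilon\colon R\to L$, and
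\begin{equation}\label{eq:sec}
\epsilon(s(a))=a\ ,\qquad s(a)-s(b)\in R^\times\quad\text{for }a\ne b\ .
\end{equation}

\begin{lem}\label{lem:Y}
We have $\cd(\cA(Y))\le\cd(K)+r-1$.
\end{lem}

\begin{proof}
Since $K$-theory commutes with filtered colimits of rings, it suffices to prove the following claim. If $U\subseteq\bA^d_K$ is the complement of finitely many affine hyperplanes, then $H^i(U,\Q(n))=0$ for $i>\cd(K)+d$.

If there are no hyperplanes, this is homotopy invariance. Otherwise we write $U=U_1\setminus U_2$, where $U_1$ is the complement of all hyperplanes but one and $U_2$ is the trace of the last one on $U_1$. We conclude by induction on the number of hyperplanes from the exact sequence
$$H^i(U_1,\Q(n))\to H^i(U,\Q(n))\to H^{i-1}(U_2,\Q(n-1))\ .$$
\end{proof}

We abbreviate $C:=\cA(Y)$ and $B:=\cA(\Spec L)$ and apply Lemma \ref{lem:fac} to the morphism $C\to B$ induced by $\epsilon$. This gives morphisms of algebras
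\begin{equation}\label{eq:D}
\cA(\Spec K)\to C\to D\xrightarrow{f}B\ ,\qquad f\text{ tight},\quad\cd(D)\le\cd(K)+r-1\ .
\end{equation}

\begin{ddd}
A motive in $\cH(B)$ is \emph{liftable} if it belongs to the essential image of $f_!\colon\cH(D)\to\cH(B)$.
\end{ddd}

By \eqref{eq:D}, the pull-back of any object of $\cH(\Spec K)$ is liftable.

\begin{ex}
For a quadratic extension, $Y$ is the affine line over $K$ with all rational points removed. The variables of weight one adjoined in Lemma \ref{lem:fac} have degree zero and form a basis of $\ker(R^\times\to L^\times)\otimes\Q$. One can think of them as logarithms of units which take the value $1$ at the point $\epsilon$.
\end{ex}

\subsection{Punctured lines}

The next proposition is the only place where we use \eqref{eq:sec}.

\begin{prop}\label{prop:rig}
Let $\Sigma\subset L$ be a finite set, $U:=\bA^1_L\setminus\Sigma$, and $a,b\in L\setminus\Sigma$. If $M\in\cH(U)$ and $a^*M$ is liftable, then so is $b^*M$.
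\end{prop}

\begin{proof}
By \eqref{eq:sec}, distinct elements of $L$ give disjoint sections of $\bA^1_Y$. So $\tilde U:=\bA^1_Y\setminus s(\Sigma)$ has the sections $s(a)$ and $s(b)$, and its base change along $\epsilon$ is $U$. Put $E:=\cA(\tilde U)$. By \eqref{eq:gysin}, the fibre of the augmentation $s(a)^*\colon E\to C$ is the $C$-module $\bigoplus_\Sigma C(-1)[-1]$. The same description over $L$ shows that
$$B_U:=B\otimes_CE\to\cA(U)$$
is an equivalence.

We define $D_U:=D\otimes_CE$ and let $g\colon D_U\to B_U$ be induced by $f$. The two augmentations of $E$ give morphisms $D_U\to D$ and $B_U\to B$. We denote extension of scalars along them by $a^*$ and $b^*$. On $\cH(B_U)=\cH(U)$ these are the pull-back functors of the statement, and we have $a^*g_!\simeq f_!a^*$ and $b^*g_!\simeq f_!b^*$.

We have $Q_g\simeq Q_f\otimes_CE$. Thus the map $Q_g\to Q_f$ given by $s(a)^*$ has the fibre $\bigoplus_\Sigma Q_f(-1)[-1]$, which lies in degrees $\ge2$. By d\'evissage, for $N,N'\in\cH(D_U)$ the fibre of $Q_g(N,N')\to Q_f(a^*N,a^*N')$ lies in degrees $\ge2$, too. Hence
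\begin{equation}\label{eq:inj}
H^1(Q_g(N,N'))\to H^1(Q_f(a^*N,a^*N'))\quad\text{is injective.}
\end{equation}

It suffices to show that $M$ belongs to the essential image of $g_!\colon\cH(D_U)\to\cH(B_U)$. We argue by induction on the number of integers $n$ with $w_n(M)\ne0$. Let $n$ be the smallest one, and choose an equivalence $a^*M\simeq f_!P$ with $P\in\cH(D)$. We have the fibre sequences
$$M_{>n}\to M\to B_U(n)^e\ ,\qquad P_{>n}\to P\to D(n)^e\ .$$
By the functoriality of \eqref{eq:wt}, our equivalence identifies $a^*$ of the first with $f_!$ of the second. The induction hypothesis gives $M_{>n}\simeq g_!N'$ for some $N'\in\cH(D_U)$. By Lemma \ref{lem:ff}, the resulting equivalence $f_!a^*N'\simeq f_!P_{>n}$ comes from an equivalence $a^*N'\simeq P_{>n}$.

Put $N:=D_U(n)^e$, and let $\xi\in H^1(\Map(g_!N,g_!N'))$ be the class of the first sequence. Then $a^*\xi$ is the image of the class of the second sequence in $H^1(\Map(a^*N,a^*N'))$. So $\xi$ maps to zero in $H^1(Q_f(a^*N,a^*N'))$, and by \eqref{eq:inj} it maps to zero in $H^1(Q_g(N,N'))$. Thus $\xi$ lifts to $H^1(\Map(N,N'))$, and the corresponding extension is a lift of $M$.
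\end{proof}

\section{Hyperplane arrangements}\label{s:arr}

In this section we decompose the motives of three projective spaces into liftable cells. The decomposition depends on a choice, and we show that the space of choices is contractible.

\subsection{Frames}

We fix $N\ge2$ and put $V:=L^N$, $V':=L^{N+1}$ and $W:=V\oplus V'$. We regard linear forms on $V$ or $V'$ as linear forms on $W$, and we let $Z\subset W^*$ be the set of coordinate forms of $V'$.

\begin{ddd}\label{def:frame}
A \emph{frame} is a pair $(I,J)$ of finite sets $I\subset V^*$ and $J\subset W^*$ with $|I|\ge N$ and $|J|\ge2N+1$ which satisfies the following condition: any $2N+1$ members of $I\sqcup Z\sqcup J$, at most $N$ of which belong to $I$, form a basis of $W^*$. We let $\cP$ be the set of frames, ordered by inclusion.
\end{ddd}

Frames exist: one first chooses $I$ generically in $V^*$, and then $J$ generically in $W^*$.

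\begin{lem}\label{lem:gen}
Given finitely many frames $(I_\nu,J_\nu)$ and integers $p\ge N$ and $q\ge2N+1$, there is a frame $(I_0,J_0)$ with coefficients in $K$, with $|I_0|=p$ and $|J_0|=q$, such that all the disjoint unions $(I_\nu\sqcup I_0,J_\nu\sqcup J_0)$ are frames.
\end{lem}

\begin{proof}
We must ensure that finitely many determinants do not vanish. They are polynomials over $L$ in the coefficients of the new forms. None of them is identically zero: we can replace the new forms which occur in it by distinct members of $I_\nu$, respectively $J_\nu$, which do not occur in it. There are enough such members because $|I_\nu|\ge N$ and $|J_\nu|\ge2N+1$. Since $K$ is infinite, the product of the determinants is non-zero at some $K$-point.
\end{proof}

Restriction to $V'$ is injective on $J$. We let $\cP'$ be the set of all subsets of $(V')^*$ of the form $J|_{V'}$ for a frame $(I,J)$, ordered by inclusion.

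\begin{kor}\label{kor:contr}
The nerves of $\cP$ and $\cP'$ are weakly contractible.
\end{kor}

\begin{proof}
For a finite subposet of $\cP$ choose $x_0=(I_0,J_0)$ as in Lemma \ref{lem:gen}. The relations $x\le x\cup x_0\ge x_0$ show that its inclusion into $\cP$ is null homotopic. The same argument applies to $\cP'$.
\end{proof}

\subsection{The cell structure}

Let $(I,J)$ be a frame, and let $\bP(W)$ be the space of lines in $W$. A \emph{flat} is a non-empty linear subspace of $\bP(W)$ which is cut out by a subset of $I\cup Z$. In particular, $\bP(V)$, $\bP(V')$ and $\bP(W)$ are flats. Any $N$ members of $I$ span $V^*$, so at most $N$ of them are needed to cut out a flat. By Definition \ref{def:frame} it follows that
\begin{equation}\label{eq:trans}
\begin{array}{c}\text{any $d+1$ members of $J$ restrict to a basis}\\ \text{of the linear forms on a flat of dimension $d$.}\end{array}
\end{equation}
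For a flat $\Lambda$ and a non-empty subset $\sigma\subseteq J$, let $\Lambda_\sigma\subseteq\Lambda$ be the open subscheme on which no member of $\sigma$ vanishes. We define
$$M(\Lambda,\sigma):=\cofib\Big(\colim_{\Lambda'\subsetneq\Lambda}M(\Lambda'_\sigma)\to M(\Lambda_\sigma)\Big)\ ,$$
where $\Lambda'$ runs over the poset of flats properly contained in $\Lambda$.

These definitions also make sense over $S=\Spec K$ and over an open subscheme $S\subseteq\bA^1_L$. In that case the forms have coefficients in $\mathcal O(S)$, and the determinants in Definition \ref{def:frame} are required to be units. The poset of flats depends only on the index set of $I$, and $M(\Lambda,\sigma)$ commutes with base change.

\begin{lem}\label{lem:heart}
For a frame over $S$ and a flat $\Lambda$ of relative dimension $d$ we have $M(\Lambda,\sigma)[-d]\in\cH(S)$.
\end{lem}

\begin{proof}
Choose $j_0\in\sigma$. For $\tau\subseteq\sigma\setminus\{j_0\}$ and a flat $\Lambda'\subseteq\Lambda$, let $\Lambda'(\tau)\subseteq\Lambda'$ be the locus on which the members of $\tau$ vanish and $j_0$ does not. Put $e:=|\tau|$. By \eqref{eq:trans}, $\Lambda'(\tau)$ is an affine space over $S$ if $\dim\Lambda'\ge e$, and it is empty otherwise.

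We apply \eqref{eq:gysin} successively to the equations $j/j_0$ for $j\in\sigma\setminus\{j_0\}$. By \eqref{eq:trans}, the inclusions of flats are transversal to these divisors and to their intersections. Hence the functor $\Lambda'\mapsto M(\Lambda'_\sigma)$ is an iterated extension of the functors $\Lambda'\mapsto M(\Lambda'(\tau))(e)[e]$. The latter functor is constant with value $\Q(e)[e]$ on the flats of dimension $\ge e$ and vanishes on the others, so it is the left Kan extension of this constant functor. It follows that $M(\Lambda,\sigma)$ is an iterated extension of motives
$$\tilde C_*(\Pi_e,\Q)[1]\otimes\Q(e)[e]\ ,\qquad0\le e\le d\ ,$$
where $\Pi_e$ is the poset of flats $\Lambda'\subsetneq\Lambda$ of dimension $\ge e$ and $\tilde C_*$ denotes reduced chains.

Since $I\cup Z$ spans $W^*$, the flats in $\Lambda$ together with $\emptyset$ form a geometric lattice of rank $d+1$ under reverse inclusion. The poset $\Pi_e$ is opposite to the proper part of its truncation to rank $d-e+1$, which is again a geometric lattice. By Folkman's theorem \cite{Fol66}, the proper part of a geometric lattice of rank $\rho$ has reduced homology only in degree $\rho-2$. (For $\rho=1$ it is empty.) So each of the motives above is a sum of copies of $\Q(e)[d]$.
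\end{proof}

Let $P$ be one of the spaces $\bP(V)$, $\bP(W)$, $\bP(V')$. For $d,q,p\ge0$ we define
$$F_{d,q}(P):=\colim_{\substack{\Lambda\subseteq P,\ \dim\Lambda\le d\\ \sigma\subseteq J,\ 1\le|\sigma|\le q+1}}M(\Lambda_\sigma)\ ,\qquad F_p(P):=\colim_{d+q\le p}F_{d,q}(P)\ .$$
Here the flats are ordered by inclusion and the sets $\sigma$ by reverse inclusion. In the variable $q$ this is the skeletal filtration of a \v Cech complex. The graded piece of the bifiltration in bidegree $(d,q)$ is therefore the sum of the motives $M(\Lambda,\sigma)[q]$ with $\dim\Lambda=d$ and $|\sigma|=q+1$, and
\begin{equation}\label{eq:gr}
F_p(P)/F_{p-1}(P)\simeq\bigoplus_{\Lambda\subseteq P,\ \dim\Lambda+|\sigma|-1=p}M(\Lambda,\sigma)[\,|\sigma|-1\,]\ .
\end{equation}
By Lemma \ref{lem:heart}, $F(P)$ is a cellular $B$-module. Its total module is $M(P)$ by Zariski descent, since $P$ is the largest flat in $P$ and is covered by the open subschemes $P_{\{j\}}$ for $j\in J$.

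\subsection{Lifting the cells}

\begin{prop}\label{prop:lift}
For every frame and each of the three spaces $P$, the cellular module $F(P)$ belongs to the essential image of $f_!\colon\Cell(D)\to\Cell(B)$.
\end{prop}

\begin{proof}
Call a frame \emph{good} if all its motives $M(\Lambda,\sigma)[-\dim\Lambda]$ are liftable. By Proposition \ref{prop:cell} and \eqref{eq:gr}, we must show that every frame is good. Frames with coefficients in $K$ are good by Lemma \ref{lem:heart} for $S=\Spec K$.

Given a frame $(I,J)$, choose $(I_0,J_0)$ as in Lemma \ref{lem:gen} with $|I_0|=|I|$ and $|J_0|=|J|$. We can pass from $(I_0,J_0)$ to $(I,J)$ by exchanging one form at a time. Every intermediate pair is contained in $(I\sqcup I_0,J\sqcup J_0)$ and has the right cardinalities, so it is a frame.

Consider one such step, in which $\lambda_0$ is replaced by $\lambda_1$. We put $(1-t)\lambda_0+t\lambda_1$ in place of $\lambda_0$. Each determinant in Definition \ref{def:frame} is then a polynomial in $t$ of degree at most one which does not vanish at $t=0$ and $t=1$. Their zeros thus form a finite subset $\Sigma\subset L\setminus\{0,1\}$, and we obtain a frame over $U=\bA^1_L\setminus\Sigma$. By Lemma \ref{lem:heart} and Proposition \ref{prop:rig}, if its fibre at $0$ is good, then so is its fibre at $1$.
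\end{proof}

\section{Chern classes and cohomological dimension}\label{s:chern}

\subsection{Lifting the Chern classes}\label{ss:lift}

Let $G:=GL_N(L)$, considered as a discrete group. It acts on $W=V\oplus V'$ by the standard action on $V$ and the trivial action on $V'$. For a smooth $L$-scheme $U$ with an action of $G$ we put
$$H^i_G(U,\Q(n)):=H^i\big(\Map(M(U),\Q(n))^{hG}\big)\ .$$
For $U=\Spec L$ this is $H^i(C^*(BG,B_n))$. Let $h\in H^2_G(\bP(W),\Q(1))$ be the first Chern class of $\mathcal O(1)$. Its powers define an equivariant equivalence
\begin{equation}\label{eq:pb}
M(\bP(W))\simeq\bigoplus_{j=0}^{2N}\Q(j)[2j]\ ,
\end{equation}
with trivial action on the right, and similarly for $\bP(V)$ and $\bP(V')$. The Chern classes $c_n\in H^{2n}(C^*(BG,B_n))$ of $V$ are characterized by $c_0=1$ and
\begin{equation}\label{eq:chern}
\sum_{n=0}^Nc_n\,h^{N-n}\big|_{\bP(V)}=0\ .
\end{equation}

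\begin{prop}\label{prop:chern}
For $1\le n\le N$, the class $c_n$ belongs to the image of $H^{2n}(C^*(BG,D_n))$.
\end{prop}

\begin{proof}
We first lift the three projective spaces equivariantly. Let $\cC$ be the category whose objects are frames and whose morphisms $x\to y$ are the elements $\gamma\in G$ with $\gamma x\le y$. By Corollary \ref{kor:contr}, the projection $\cC\to BG$ is a weak homotopy equivalence. So functors on $BG$ are the same as functors on $\cC$ which invert all morphisms.

The construction of Section \ref{s:arr} is functorial on $\cC$ and compatible with the inclusions of $\bP(V)$ and $\bP(V')$ into $\bP(W)$. It gives a diagram
$$F(\bP(V))\to F(\bP(W))\leftarrow F(\bP(V'))$$
in $\Fun(\cC,\Cell(B))$. By Propositions \ref{prop:cell} and \ref{prop:lift}, this diagram has an essentially unique lift to $\Fun(\cC,\Cell(D))$. We pass to total modules. The resulting functors invert all morphisms of $\cC$, since they do so after applying the conservative functor $f_!$. We thus obtain a diagram
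$$X_V\to X_W\leftarrow X_{V'}$$
in $\Fun(BG,\cT(D))$ which lifts $M(\bP(V))\to M(\bP(W))\leftarrow M(\bP(V'))$.

Next we identify $X_{V'}$. The flats in $\bP(V')$ are the coordinate subspaces, and $G$ acts trivially on $V'$. Hence the functor $F(\bP(V'))$, together with the identification of its total module with $M(\bP(V'))$, factors through $\cC\to\cP'$. By uniqueness, its lift factors through $\cP'$, too. As $\cP'$ is weakly contractible, the action of $G$ on $X_{V'}$ is trivial, compatibly with the trivial action on $M(\bP(V'))$. At a frame with coefficients in $K$ the lift is obtained by extension of scalars along $\cA(\Spec K)\to D$, again by uniqueness. We conclude that
\begin{equation}\label{eq:XV}
X_{V'}\simeq\bigoplus_{j=0}^ND(j)[2j]
\end{equation}
with trivial action, and that this lifts the decomposition of $M(\bP(V'))$ given by the powers of $h$.

Finally we consider $X:=\cofib(X_V\to X_W)$. The complexes $w_j(X)$ can be computed after applying $f_!$. By \eqref{eq:pb} we have $w_j(X)\simeq0$ for $j<N$, and $w_N(X)\simeq w_N(X_W)\simeq\Q[2N]$ with trivial action. Therefore $X_{\le N}\simeq D(N)[2N]$ with trivial action, and we get an equivariant map
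$$u\colon X_W\to X\to X_{\le N}\simeq D(N)[2N]\ .$$
By \eqref{eq:pb}, the class of $f_!u$ in $H^{2N}_G(\bP(W),\Q(N))$ has the form $\sum_{n=0}^Nu_nh^{N-n}$ with $u_n\in H^{2n}(C^*(BG,B_n))$. The number $u_0\in\Q$ is non-zero since $w_N(u)$ is an equivalence. By construction, $f_!u$ vanishes on $\bP(V)$. So \eqref{eq:chern} implies that $u_n=u_0c_n$.

The restriction of $u$ to the summand $D(N-n)[2N-2n]$ of \eqref{eq:XV} is a class in $H^{2n}(C^*(BG,D_n))$. Its image under $f$ is the coefficient of $h^{N-n}$ in the restriction of $f_!u$ to $\bP(V')$, which is $u_0c_n$.
\end{proof}

We use the following standard property of Chern classes, see \cite{Gil81,Rio10}.

\begin{fact}\label{fact}
For $m,n\ge1$, the composition
$$K_m(L)\otimes\Q\to\colim_NH_m(GL_N(L),\Q)\xrightarrow{c_n}H^{2n-m}(L,\Q(n))$$
of the Hurewicz map with the evaluation of $c_n$ is $\pm(n-1)!$ times the weight $n$ component of the Chern character. In particular, it is surjective.
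\end{fact}

\begin{theorem}\label{thm:surj}
The map $H^i(D_n)\to H^i(L,\Q(n))$ is surjective for all $i$ and $n$.
\end{theorem}

\begin{proof}
This is clear for $n\le0$. For $n\ge1$ the target vanishes unless $m:=2n-i\ge1$. In this case, by Fact \ref{fact}, each of its elements is the value of $c_n$ on a class in $H_m(GL_N(L),\Q)$ for some $N\ge\max(n,2)$. By Proposition \ref{prop:chern}, the evaluation of $c_n$ factors through $H^i(D_n)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

If $K$ is infinite, then Theorem \ref{thm:surj} and \eqref{eq:D} give
$$\cd(L)\le\cd(D)\le\cd(K)+[L:K]-1\ .$$
If $K$ is finite, then $\cd(L)=0$ by Quillen's theorem \cite{Qui72}.

Every global field has motivic cohomological dimension one. For a number field this follows from Borel's theorem \cite{Bor74} and the comparison of his regulator with Beilinson's \cite{Bei84}: the groups $K_{2n}$ are torsion for $n\ge1$, and $K_{2n-1}\otimes\Q$ is of pure weight $n$. For a global function field, $K_m$ is torsion for all $m\ge2$ by Harder's theorem \cite{Har77}. If $k$ is a global field, then the localization sequence
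$$H^i(k,\Q(n))\to H^i(k(x),\Q(n))\to\bigoplus_{z}H^{i-1}(k(z),\Q(n-1))\ ,$$
in which $z$ runs over the closed points of $\bA^1_k$, shows that $\cd(k(x))\le2$. This gives the second assertion.\qed

\begin{ex}
For a tower of fields one can apply Theorem \ref{thm:B} to each step. Let $L$ be the function field of the Fermat curve $x^\ell+y^\ell=1$ over a number field, and write $\ell=p_1\cdots p_t$ as a product of primes. Then $\cd(L)\le2+\sum_j(p_j-1)$. For $\ell=2^t$ this bound is $t+2$.
\end{ex}

\subsection{Arithmetic surfaces and surfaces over finite fields}

\begin{proof}[Proof of Theorem \ref{thm:A} and Corollary \ref{kor:hyp}]
The closed fibres of $X\to\Spec\Z$ are schemes of dimension at most one over finite fields. By localization and the theorems of Quillen and Harder just quoted, the $K$-groups of their categories of coherent sheaves are torsion in degrees $m\ge2$. So $K_m(X)\to K_m(X\otimes\Q)$ is rationally injective for $m\ge2$.

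There are a number field $k$ and a component $\Gamma$ of $X\otimes k$ whose function field $L$ has degree at most $r$ over $k(x)$. Since $\Gamma\to X\otimes\Q$ is finite, flat and surjective, pull-back along it is rationally injective on $K$-groups. Both pull-backs commute with the Adams operations. It thus suffices to show that $H^i(\Gamma,\Q(n))=0$ for $i\ge r+2$. In the localization sequence
$$\bigoplus_{z}H^{i-2}(k(z),\Q(n-1))\to H^i(\Gamma,\Q(n))\to H^i(L,\Q(n))\ ,$$
the right term vanishes by Theorem \ref{thm:B}. The left term vanishes because the residue fields $k(z)$ of the closed points are number fields and $i-2\ge2$.

For proper $X$ the target of the regulator vanishes in the same range, since $i\ge4$. Corollary \ref{kor:hyp} is the case $r=2$.
\end{proof}

\begin{ex}
The range in Corollary \ref{kor:hyp} is optimal. Let $X$ be proper and $n\ge4$ be even, so that $K_{2n-3}(\Q)^{(n-1)}\ne0$. Pull-back to a closed point of $X\otimes\Q$, followed by the Gysin map, sends this group to $H^3(X\otimes\Q,\Q(n))=H^3(X,\Q(n))$. This map is injective, since its composition with the push-forward to $\Spec\Q$ is multiplication by the degree of the point.
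\end{ex}

\begin{proof}[Proof of Corollary \ref{kor:P}]
The function field $L$ of $X$ has degree $r$ over $k(x)$, where $k$ is the rational function field in one variable over the finite ground field. So $H^i(L,\Q(n))=0$ for $i\ge r+2$ by Theorem \ref{thm:B}. The other contributions to $H^i(X,\Q(n))$ in the coniveau spectral sequence come from groups of weight $n-1$ of global function fields and from groups of weight $n-2$ of finite fields. They vanish for $n\ge3$ by the theorems of Harder and Quillen.
\end{proof}

\end{document}
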